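# A Cut Distance for Hypergraph Limits with a Polynomial Inverse Counting Lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two large graphs have similar subgraph densities exactly when their vertex sets can be overlaid so that they are close in cut norm. For $r$-uniform hypergraphs with $r\ge3$, the two direct extensions of the cut norm fail, and the inverse counting lemma of Elek and Szegedy has no explicit rate. In this work, we show that if the $k$-vertex samples of two hypergraph limits are within total variation distance $1/2$, then a single overlay of their vertices matches the counts of all hypergraphs on at most $s$ vertices, across all tuples of vertex sets, with error $(C\log k)^sk^{-1/4}$. Here $C$ is an absolute constant. This yields a distance that equals the cut distance for graphs, metrizes hypergraph convergence for every $r$, and obeys an inverse counting lemma with rate $k^{-1/4+o(1)}$. We also prove that the densities of linear hypergraphs control the vertex cut distance at a polynomial rate. Lastly, we derive a bound for tensor block models that does not depend on the numbers of latent groups.

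## 1. Introduction

Comparing large networks is a basic task in combinatorics, statistics and property testing. One may compare them locally, by counting small subgraphs, or globally, by overlaying their vertex sets. For dense graphs the two approaches agree. Specifically, Borgs et al. (2008) showed that a small cut distance implies similar subgraph densities, and they proved a converse known as the *inverse counting lemma*. In the form of Lovász (2012, Lemma 10.32), it states that two graphons whose $k$-vertex densities differ by at most $2^{-k^2}$ have cut distance at most $50/\sqrt{\log k}$.

Many relations involve more than two entities, and the corresponding limit theory has received considerable attention. For instance, Elek and Szegedy (2012) constructed limits of uniform hypergraphs, which are closely related to the exchangeable arrays of Hoover (1979) and Aldous (1981). Zhao (2015) gave a construction by weak regularity, and Karpinski and Markó (2014) treated colored and directed hypergraphs. However, the global side of this theory is incomplete. Lovász (2009) noted that no good extension of the cut distance to hypergraphs had been found, and Zhao (2015) asked for a simple and useful distance that induces the topology of homomorphism densities.

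The objective of our work is to obtain such a distance together with a polynomial inverse counting lemma. Three difficulties arise. A hypergraph limit has latent variables on pairs and larger sets, so its edges are dependent even given the vertex variables. A tensor of order at least three has no spectral decomposition that could be used to align two models. Moreover, the classical proof compares each model with its own sample, and this route cannot beat a logarithmic rate (Klopp and Verzelen, 2019).

Our contributions are fourfold. First, we prove an inverse theorem for labelled tensors of any order, in which only tuples that pairwise share at most one index are observed. Second, we deduce a polynomial inverse counting lemma for arbitrary hypergraph limits, with one vertex overlay serving all small hypergraphs at once. Third, we obtain polynomial bounds for linear hypergraph densities and for models with a separate latent group structure in each mode. Lastly, we give lower bounds showing that the rate cannot be faster than polynomial. We do not determine the optimal exponent.

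Section 2 introduces the distance and compares it with earlier notions. Section 3 states the main results, Section 4 gives two extensions, and Section 5 concludes. All proofs are in the Appendix.

## 2. Cut Distance for Hypergraph Limits

### 2.1 Notations and Tensor Algebra

Denote $[n]=\{1,\dots,n\}$. Logarithms are natural, and $C,C_1,C_2$ are absolute constants, where $C$ may change from line to line. We write $|\cdot|$ for a Euclidean norm, and $\|\cdot\|_{\rm op}$ and $\|\cdot\|_F$ for the operator and Frobenius norms. For $g\in\mathbb R^n$, let $\|g\|_n^2=n^{-1}\sum_i g(i)^2$. For a sequence $X=(X_1,\dots,X_n)$ and a tuple $e=(i_1,\dots,i_s)$, let $X_e=(X_{i_1},\dots,X_{i_s})$.

All probability spaces are standard. Let $\pi$ be a coupling of $(\Omega,\mu)$ and $(\Omega',\nu)$, which we also call an *overlay*. For bounded measurable $K:\Omega^s\to\mathbb R$ and $K':\Omega'^s\to\mathbb R$, define
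$$
\|K-K'\|_\pi=\sup_{f_1,\dots,f_s}\Big|\int\{K(x_1,\dots,x_s)-K'(y_1,\dots,y_s)\}\prod_{l=1}^s f_l(x_l,y_l)\,d\pi(x_l,y_l)\Big|,
$$
where each $f_l:\Omega\times\Omega'\to[0,1]$ is measurable. By multilinearity, it suffices to take indicators of sets.

An *$r$-uniform hypergraphon* on $(\Omega,\mu)$ is a measurable $[0,1]$-valued function $W$ that is invariant under permutations of $[r]$. Its arguments are $x_i\in\Omega$ for $i\in[r]$, and $\zeta_I\in[0,1]$ for $I\subset[r]$ with $2\le|I|\le r-1$.

The random hypergraph $\mathbb G(k,W)$ on $[k]$ is generated as follows. Draw independent $x_i\sim\mu$ for the vertices, and independent uniform $\zeta_I$ for the subsets of size $2,\dots,r-1$. Then include each $r$-set independently, with probability given by $W$ at the variables of its subsets. A finite hypergraph is the special case where $\mu$ is uniform on its vertices and $W$ is the edge indicator. For a hypergraph $F$ on $[v]$, the homomorphism density is $t(F,W)=P\{F\subset\mathbb G(v,W)\}$.

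### 2.2 Motivating Example and a Simple Distance

Let $\overline W(x_1,\dots,x_r)$ be the average of $W$ over the variables $\zeta_I$. The simplest extension of the cut distance is the *vertex cut distance*
$$
\delta_\square(U,W)=\inf_\pi\|\overline U-\overline W\|_\pi .
$$

The following example from Zhao (2015) shows that it is too weak. Take $r=3$, $U=I(\zeta_{12},\zeta_{13},\zeta_{23}\le1/2)$ and $W\equiv1/8$. Thus $U$ describes the triangles of a random graph. We have $\delta_\square(U,W)=0$, but the complete hypergraph on four vertices has density $2^{-6}$ in $U$ and $2^{-12}$ in $W$.

Testing against functions of pairs repairs this defect. However, Zhao (2015) observed that the resulting norm is too strong, since two large samples of $U$ are typically far apart in it. We therefore keep vertex sets as tests and enlarge the family of tensors being tested.

### 2.3 General Distance in Tensor Form

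For an $r$-uniform hypergraph $F$ on $[v]$ with $v=v(F)\ge r$, define the order-$v$ tensor
$$
p_F^W(x_1,\dots,x_v)=P\{\mathbb G(v,W)=F\mid x_1,\dots,x_v\}.
$$
Its integral over $S_1\times\dots\times S_v$ is the density of induced copies of $F$ whose $l$th vertex lies in $S_l$.

**Definition 1 (Hypergraph Cut Distance).** For $r$-uniform hypergraphons $U$ and $W$, let
$$
\Delta(U,W)=\inf_\pi\ \sup_F\ 2^{\,r^2-v(F)^2}\,\|p_F^U-p_F^W\|_\pi .
$$

**Proposition 1.** *The function $\Delta$ is a pseudometric, and $\Delta\ge\delta_\square$, with equality when $r=2$. Moreover, the induced densities of $F$ in $U$ and $W$ differ by at most $2^{v(F)^2-r^2}\Delta(U,W)$.*

**Remark 1 (Role of the Overlay).** The counting inequality in Proposition 1 is built into the definition. The substance lies in the converse, where global densities must produce one overlay that works for every $F$ and all sets $S_l$. No correspondence between the variables $\zeta_I$ of the two models is asserted.

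### 2.4 Comparisons with Existing Literature

**Hypergraph limits.** The inverse counting lemma of Elek and Szegedy (2012) concludes that hypergraphs with similar densities have similar regular partitions. It is derived from their limit theory and has no explicit rate. In contrast, we construct an overlay, use no regularity lemma, and obtain the exponent $1/4$ for every $r$. Counting copies inside vertex subsets goes back to the hereditary quasirandomness of Simonovits and Sós (1997).

**Linear hypergraphs.** A hypergraph is *linear* if any two of its edges share at most one vertex. Kohayakawa et al. (2010) and Conlon et al. (2012) related the counts of linear hypergraphs to edge distribution over vertex sets. The distance $\delta_\square$ appears in Bollobás et al. (2010), and its relation to linear densities is studied by Backhausz et al. (2025). We are not aware of a polynomial inverse bound for it.

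**Projected Wasserstein distances.** Our main analytic tool compares transport costs uniformly over linear maps. The associated minimax principle underlies the subspace robust distance of Paty and Cuturi (2019). Boedihardjo (2024) and Vasan (2025) bound projected distances between a measure and its own empirical measure. We need a different, one-sided bound, which compares two population measures through two samples with arbitrary dependence between them.

## 3. Theoretical Properties

### 3.1 Inverse Theorem for Labelled Tensors

Let $s\ge2$ and let $A$ be a finite set of labels. A *labelled tensor* on $(\Omega,\mu)$ is a measurable map $K=(K_a)_{a\in A}$ from $\Omega^s$ to the probability vectors on $A$. No symmetry is required.

**Definition 2 (Linear Design).** A linear design on $[n]$ is a list $D=(e_t)$ of ordered $s$-tuples of distinct elements of $[n]$, any two of which share at most one element. Draw $X_1,\dots,X_n$ independently from $\mu$, and then draw conditionally independent labels $\xi_t\sim K(X_{e_t})$. The law of $(\xi_t)$ is denoted by $P_K^D$.

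Let $K$ and $K'$ be labelled tensors on $(\Omega,\mu)$ and $(\Omega',\nu)$, and let $n\ge3$. We require two conditions.

**Assumption 1 (Label Set).** $|A|\le e^n$.

**Assumption 2 (Indistinguishability).** $d_{\rm TV}(P_K^D,P_{K'}^D)\le1/2$ for every linear design $D$ on $[n]$.

Assumption 1 is used only in a union bound. Assumption 2 involves at most $\binom n2$ entries at a time, whatever the order $s$. Neither condition imposes smoothness, low rank or separation between latent groups.

**Theorem 1.** *Under Assumptions 1–2, there is an overlay $\pi$ such that*
$$
\max_{a\in A}\|K_a-K'_a\|_\pi\le (C\log n)^s\,n^{-1/4}.
$$

The proof first couples two latent samples so that the sampled tensors are close. It then uses a transport inequality to convert the pairing of sample points into an overlay of the populations. At no stage is a population approximated in cut distance by its own sample.

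### 3.2 Inverse Counting Lemma for Hypergraph Limits

Distinct tuples of a linear design contain no common pair. Hence the subhypergraphs induced on them are independent given the vertex variables, and Theorem 1 applies to general hypergraphons.

**Theorem 2.** *Let $U,W$ be $r$-uniform hypergraphons, with $r\ge2$, and let $k\ge16$. Suppose that*
$$
d_{\rm TV}\{\mathbb G(k,U),\mathbb G(k,W)\}\le1/2. \tag{1}
$$
*This holds in particular if $|t(F,U)-t(F,W)|\le3^{-\binom kr}$ for all $F$ on $[k]$. Then the following conclusions hold.*

*(i) For every $s\ge r$, there is an overlay $\pi$ such that*
$$
\|p_F^U-p_F^W\|_\pi\le(C\log k)^s\,k^{-1/4}\qquad\text{for all $F$ with } r\le v(F)\le s .
$$

*(ii)* $\ \Delta(U,W)\le2^{r^2}k^{-1/4}\exp\{C\sqrt{\log k}\,\log\log k\}$.

Theorem 2 implies that, for fixed $r$, any two given hypergraph limits with $\Delta\ge\varepsilon$ are distinguished by a sample of $\varepsilon^{-4-o(1)}$ vertices. Together with Proposition 1, it gives the following answer to the question of Zhao (2015).

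**Corollary 1.** *We have $\Delta(W_j,W)\to0$ if and only if $t(F,W_j)\to t(F,W)$ for every $r$-uniform $F$.*

### 3.3 Lower Bounds

**Proposition 2.** *For every $r\ge2$, there is $c_r>0$ such that the following hold for all $k\ge\max(8,r)$.*

*(i) There are $U,W$ satisfying (1) with $\delta_\square(U,W)\ge c_rk^{-1/2}$.*

*(ii) There are $U,W$ with identical densities of all $F$ on $[k]$ and with $\delta_\square(U,W)\ge c_rk^{-1}$.*

Consequently, the best exponent under (1) lies between $1/4$ and $1/2$, and the rate stays polynomial even if the densities agree exactly.

## 4. Model Extensions

### 4.1 Densities of Linear Hypergraphs

For the vertex cut distance, the hypothesis is needed only for linear hypergraphs.

**Theorem 3.** *Let $r\ge2$ and $k\ge3$. If $|t(F,U)-t(F,W)|\le2^{-k^2}$ for every linear $r$-uniform $F$ on $[k]$, then*
$$
\delta_\square(U,W)\le(C\log k)^r\,k^{-1/4}.
$$

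The tolerance is the same as in the classical lemma for graphs. It does not deteriorate with $r$, and neither does the exponent.

### 4.2 Separate Latent Groups in Each Mode

Let $M:\Omega_1\times\dots\times\Omega_s\to[0,1]$ be measurable, where $\Omega_l$ carries a probability measure $\mu_l$. In mode $l$, draw $n$ independent memberships $x_i^{(l)}\sim\mu_l$, independently across modes. We observe a binary array on $[n]^s$ whose entries are conditionally independent with means $M(x^{(1)}_{i_1},\dots,x^{(s)}_{i_s})$. For finite $\Omega_l$, this is the tensor block model (Wang and Zeng, 2019) with random memberships.

**Corollary 2.** *Let $n\ge3$. Suppose the arrays generated by $(M,\mu_1,\dots,\mu_s)$ and $(M',\nu_1,\dots,\nu_s)$ are within total variation distance $1/2$. Then there are couplings $\pi_l$ of $\mu_l$ and $\nu_l$ such that, for all $[0,1]$-valued $f_1,\dots,f_s$,*
$$
\Big|\int\{M(x)-M'(y)\}\prod_{l=1}^sf_l(x_l,y_l)\,d\pi_l(x_l,y_l)\Big|\le(C\log n)^s\,n^{-1/4}.
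$$

The numbers of groups may differ between the two models and may be arbitrarily large.

## 5. Concluding Remarks

In this work, we extend the cut distance to hypergraph limits and prove a polynomial inverse counting lemma for it. Several questions remain. It would be interesting to close the gap between the exponents $1/4$ and $1/2$, and to remove the logarithmic factors. Furthermore, our overlay is constructed from both models, so the result concerns two given models and does not provide an estimator. Lastly, a quantitative form of the uniqueness of the variables attached to pairs and larger sets needs further investigation.

## Appendix A. Notations

Set $L=\log n$ and $\varepsilon=n^{-1/4}L$. For samples $X\in\Omega^n$ and $Y\in\Omega'^n$, denote the empirical measures by $\hat\mu$ and $\hat\nu$. When $\Omega$ is finite and $\sigma_1,\dots,\sigma_s$ are signed measures on it, write
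$$
K_a(\sigma_1,\dots,\sigma_s)=\sum_{x_1,\dots,x_s}K_a(x_1,\dots,x_s)\prod_l\sigma_l(x_l).
$$
Let $K_a^l[\sigma]$ be the function on $\Omega^{s-1}$ obtained by integrating the $l$th argument of $K_a$ against $\sigma$. We abbreviate $K_a^l[x]$ for a point mass at $x$. On the remaining $s-1$ arguments, define
$$
\lambda_l=\hat\mu^{\otimes(l-1)}\otimes\mu^{\otimes(s-l)}.
$$
Finally, let $\omega=\mu+\hat\mu$ and $\|\sigma\|_*^2=\sum_x\sigma(x)^2/\omega(x)$.

## Appendix B. Proof of Main Theorems

### B.1 Proof of Theorem 1

The left side of the claimed bound is at most one. By enlarging $C$, we may therefore assume that $n$ exceeds a large absolute constant and that $s\le\log n$.

**Step 1. Reduction to finite spaces.** Choose finite partitions of $\Omega$ and $\Omega'$ so that the block averages $\widetilde K,\widetilde K'$ satisfy
$$
\sum_a\|K_a-\widetilde K_a\|_{L^1}\le\eta,\qquad \sum_a\|K'_a-\widetilde K'_a\|_{L^1}\le\eta,\qquad \eta=0.1\,n^{-2}.
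$$
A linear design has at most $\binom n2$ tuples. Hence $\widetilde K,\widetilde K'$ satisfy Assumption 2 with $0.6$ in place of $1/2$.

A coupling of the two partitions lifts to an overlay of $\mu$ and $\nu$, by taking product measures inside each pair of cells. The lift preserves $\|\widetilde K_a-\widetilde K'_a\|_\pi$, and returning to $K,K'$ costs at most $2\eta$. We may thus assume that $\Omega,\Omega'$ are finite, that all points have positive mass, and that Assumption 2 holds with $0.6$.

**Step 2. Choice of the overlay.** Let $H_1$ be the direct sum of copies of $L^2(\mu^{\otimes(s-1)})$ indexed by $(l,a)\in[s]\times A$, and define
$$
u(x)=s^{-1/2}\big(K_a^l[x]\big)_{l,a}\in H_1 .
$$
Since $\sum_aK_a^2\le1$, we have $|u(x)|\le1$. Define $H_2$ and $w(y)\in H_2$ from $K'$ in the same way. We regard both maps as taking values in $H=H_1\oplus H_2$.

Couple $X\sim\mu^{\otimes n}$ and $Y\sim\nu^{\otimes n}$ as in Lemma 4, whose conclusion holds with probability at least $0.38$. The events $X\in\mathcal X$ and $Y\in\mathcal Y$ of Lemma 1 each fail with probability at most $0.05$. The conclusions of Lemma 3 for $(K,X)$ and for $(K',Y)$ each fail with probability at most $0.01$. Hence there is an outcome $(X,Y)$ for which all these statements hold. Fix it, and let $\pi$ be the overlay given by Lemma 2.

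**Step 3. Replacement of test functions.** Fix $a\in A$ and $f_1,\dots,f_s$ with values in $[0,1]$. Let $g_l\in\mathbb R^n$ be the vector associated with $f_l$ by Lemma 2, so that $\|g_l\|_n\le C_2L$. Let $\alpha_l,\alpha'_l$ be the two marginals of the measure $f_l\pi$, and put
$$
\gamma_l=\frac1n\sum_ig_l(i)\delta_{X_i},\qquad\gamma'_l=\frac1n\sum_ig_l(i)\delta_{Y_i},\qquad\sigma_l=\alpha_l-\gamma_l .
$$
We have $0\le d\alpha_l/d\mu\le1$. Jensen's inequality gives $\|d\gamma_l/d\hat\mu\|_{L^2(\hat\mu)}\le C_2L$. Consequently $\|\sigma_l\|_*\le2C_2L$.

The $H_1$-component of the error in Lemma 2 is $\sum_x\sigma_l(x)u(x)$. Therefore
$$
\sum_{b\in A}\|K_b^l[\sigma_l]\|^2_{L^2(\mu^{\otimes(s-1)})}\le sC_2^2\varepsilon^2 .
$$
By Lemma 3 and the identity $n^{-1/2}L^2=\varepsilon^2$, it follows that
$$
\|K_a^l[\sigma_l]\|_{L^2(\lambda_l)}\le\big(s+160s^{3/2}\big)^{1/2}C_2\varepsilon\le13sC_2\varepsilon .
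$$
We now replace one argument at a time:
$$
K_a(\alpha_1,\dots,\alpha_s)-K_a(\gamma_1,\dots,\gamma_s)=\sum_{l=1}^sK_a(\gamma_1,\dots,\gamma_{l-1},\sigma_l,\alpha_{l+1},\dots,\alpha_s).
$$
By the Cauchy–Schwarz inequality in $L^2(\lambda_l)$, the $l$th term has absolute value at most $13sC_2\varepsilon(C_2L)^{l-1}$. Thus
$$
|K_a(\alpha_1,\dots,\alpha_s)-K_a(\gamma_1,\dots,\gamma_s)|\le13s^2(C_2L)^sn^{-1/4}. \tag{2}
$$
Using the $H_2$-component, the same bound holds for $K'_a,\alpha'_l,\gamma'_l$.

**Step 4. Conclusion.** The measures $\gamma_l$ and $\gamma'_l$ use the same vector $g_l$. Hence Lemma 4 yields
$$
|K_a(\gamma_1,\dots,\gamma_s)-K'_a(\gamma'_1,\dots,\gamma'_s)|\le32s^4(C_2L)^sn^{-1/3}.
$$
The integral in the definition of $\|K_a-K'_a\|_\pi$ equals $K_a(\alpha_1,\dots,\alpha_s)-K'_a(\alpha'_1,\dots,\alpha'_s)$. By (2), its absolute value is at most
$$
58s^4(C_2L)^sn^{-1/4}\le(CL)^sn^{-1/4}.\qquad\square
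$$

### B.2 Proof of Proposition 1

The value of $\|K-K'\|_\pi$ is unchanged if $\pi$ is extended to a larger probability space, because each test function can be replaced by its conditional expectation. Gluing two overlays along their common marginal then gives the triangle inequality. Symmetry is clear, and the diagonal overlay gives $\Delta(W,W)=0$.

Taking $F$ to be a single edge gives $\Delta\ge\delta_\square$. Taking all $f_l=1$ gives the counting inequality.

For $r=2$, the tensor $p_F^U$ is a product of $\binom v2$ factors of the form $U$ or $1-U$. Replace them one at a time by the factors of $W$. In each resulting term, fix all variables except the two in the replaced factor. The other factors then act as $[0,1]$-valued test functions, so
$$
\|p_F^U-p_F^W\|_\pi\le\tbinom v2\|U-W\|_\pi .
$$
Since $\binom v22^{4-v^2}\le1$, we obtain $\Delta=\delta_\square$. $\square$

### B.3 Proof of Theorem 2 and Corollary 1

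We use the following consequence of inclusion–exclusion. Let $\xi,\xi'\in\{0,1\}^m$ be random. Suppose that, for every $T\subset[m]$, the probabilities that all coordinates in $T$ equal one differ by at most $\eta$. Then
$$
d_{\rm TV}(\xi,\xi')\le\tfrac12\sum_{T\subset[m]}2^{m-|T|}\eta=\tfrac12\,3^m\eta. \tag{3}
$$
With $m=\binom kr$, this shows that the density condition implies (1).

**1. Proof of (i).** We may assume $e^s\le k^{1/4}$, since otherwise the bound is trivial. Let $A$ consist of all $r$-uniform hypergraphs on $[v]$, for $r\le v\le s$. Then $|A|\le s\,2^{2^s}\le e^k$. Put $q=s-r+1$ and define
$$
K_F(x_1,\dots,x_s)=q^{-1}p_F^U(x_1,\dots,x_{v(F)}).
$$
Define $K'$ from $W$ in the same way. These are labelled tensors.

Let $D=(e_t)$ be a linear design on $[k]$. Draw independent uniform $v_t\in\{r,\dots,s\}$. Let $\xi_t$ be the subhypergraph of $\mathbb G(k,U)$ induced on the first $v_t$ entries of $e_t$, labelled in that order.

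Given the vertex variables, $\xi_t$ depends only on $v_t$ and on the randomness attached to subsets of $e_t$ of size at least two. These subsets are different for different $t$. Hence $(\xi_t)$ has law $P_K^D$. The same procedure applied to $\mathbb G(k,W)$ gives $P_{K'}^D$, so (1) implies Assumption 2.

Apply Theorem 1 and take $f_l=1$ for $l>v(F)$. The claim follows, as $q\le2^s$.

**2. Proof of (ii).** Let $s=\lceil\sqrt{\log_2k}\,\rceil$. Every $F$ with $v(F)>s$ contributes at most $2^{r^2}/k$ to the supremum in Definition 1, for any overlay. If $s\ge r$, then (i) bounds the other contributions by $(C\log k)^sk^{-1/4}$. This proves (ii).

**3. Proof of Corollary 1.** If all densities converge, then for each $k$ condition (1) eventually holds, and (ii) gives $\Delta(W_j,W)\to0$. Conversely, Proposition 1 gives convergence of the induced densities, and $t(F,\cdot)$ is a finite sum of these. $\square$

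### B.4 Proof of Theorem 3 and Corollary 2

For Theorem 3, take $s=r$, $A=\{0,1\}$, $K_1=\overline U$ and $K'_1=\overline W$. Any sublist of a linear design forms a linear hypergraph $F$. Its edges involve disjoint families of variables $\zeta_I$, so the probability under $P_K^D$ that all its labels equal one is $t(F,U)$. By (3),
$$
d_{\rm TV}(P_K^D,P_{K'}^D)\le\tfrac12\,3^{\binom k2}2^{-k^2}\le\tfrac12 .
$$
Theorem 1 now applies.

For Corollary 2, take $\Omega=\prod_l\Omega_l$ with the product measure, $A=\{0,1\}$, and
$$
K_1(x^1,\dots,x^s)=M(x^1_1,\dots,x^s_s),
$$
where $x^l_l$ is the $l$th coordinate of $x^l\in\Omega$. Define $K'$ likewise. Then $P_K^D$ is the law of the array entries indexed by $D$, so Assumption 2 holds. Let $\pi$ be given by Theorem 1, and let $\pi_l$ be its marginal on $\Omega_l\times\Omega'_l$. Restricting $f_l$ to functions of these two coordinates gives the result. $\square$

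### B.5 Proof of Proposition 2

**1. Proof of (i).** Use the kernel $x_1\cdots x_r$ on $\{0,1\}$, with vertex laws Bernoulli$(1/2)$ and Bernoulli$(1/2+\eta)$, where $\eta=1/(4\sqrt k)$. Their Kullback–Leibler divergence is at most $4\eta^2$. By Pinsker's inequality, the distance in (1) is at most $\eta\sqrt{2k}<1/2$. The edge densities differ by at least $r2^{1-r}\eta$, which is a lower bound for $\delta_\square$.

**2. Proof of (ii).** Let $\mu$ be uniform on the angles $2j\pi/k$, and let $\nu$ be uniform on the angles $(2j+1)\pi/k$, for $0\le j<k$. Put $\rho(x)=(3+\cos x)/4$. Join vertices $i,j$ with probability $\rho(x_i)\rho(x_j)$, and take the $r$-cliques of this graph as edges. This defines $U$ under $\mu$ and $W$ under $\nu$.

The law of the graph on $[k]$ depends only on the moments of $\rho$ up to order $k-1$. These agree under $\mu$ and $\nu$, so all densities on $[k]$ agree.

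Both averaged kernels equal $\prod_i\rho(x_i)^{r-1}$. Let $b=E_\mu\rho^{r-1}=E_\nu\rho^{r-1}\ge2^{1-r}$. Taking $f_2=\dots=f_r=1$ gives
$$
\|\overline U-\overline W\|_\pi\ge\tfrac12b^{r-1}E_\pi|\rho(x)^{r-1}-\rho(y)^{r-1}|.
$$
After reflection into $[0,\pi]$, the angles $x$ and $y$ always differ by at least $\pi/k$. With probability at least $1/4$, the reflected $x$ lies in $[\pi/4,3\pi/4]$, and then $|\cos x-\cos y|\ge\pi\sin(\pi/8)/k$. As $\rho\ge1/2$, the claim follows. $\square$

## Appendix C. Technical Lemmas

In this appendix $\Omega,\Omega'$ are finite with positive point masses, $n$ exceeds a large absolute constant, and $2\le s\le\log n$. In Lemmas 1–2, $H$ is any finite-dimensional Euclidean space, and $u:\Omega\to H$ and $w:\Omega'\to H$ satisfy $|u|,|w|\le1$. Write $z(x,y)=u(x)-w(y)$ and $z_i=z(X_i,Y_i)$.

**Lemma 1 (One-sided Transport Inequality).** *There are sets $\mathcal X\subset\Omega^n$ and $\mathcal Y\subset\Omega'^n$, of probability at least $0.95$ under $\mu^{\otimes n}$ and $\nu^{\otimes n}$ respectively, with the following property. For all $X\in\mathcal X$, $Y\in\mathcal Y$ and all linear $B:H\to H$ with $\|B\|_F\le1$,*
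$$
\min_\pi E_\pi|Bz|\le\frac{2L}n\sum_{i=1}^n|Bz_i|+C_1\varepsilon .
$$

*Proof.* **Step 1. Dimension reduction.** Let $\Sigma_u=Euu^\top$ and $\Sigma_w=Eww^\top$. Let $P$ project onto the eigenvectors of $\Sigma_u+\Sigma_w$ with eigenvalue above $n^{-1/2}$. Since the trace is at most two, the rank $d$ of $P$ is at most $2\sqrt n$.

The empirical matrix $\hat\Sigma_u$ satisfies $E\|\hat\Sigma_u-\Sigma_u\|_F^2\le1/n$. We require in the definition of $\mathcal X$ that $\|\hat\Sigma_u-\Sigma_u\|_F\le10n^{-1/2}$, which fails with probability at most $0.01$. We impose the analogous condition on $\mathcal Y$. Then
$$
E_\mu|B(I-P)u|^2\le n^{-1/2},\qquad E_{\hat\mu}|B(I-P)u|^2\le11n^{-1/2},
$$
and likewise for $w$. Replacing $B$ by $BP$ therefore changes both $\min_\pi E_\pi|Bz|$ and $n^{-1}\sum_i|Bz_i|$ by at most $7n^{-1/4}$. This settles the case $d=0$, so we assume $d\ge1$.

**Step 2. Dyadic blocks.** Identify the range of $P$ with $\mathbb R^d$. By the singular value decomposition, there is a $d\times d$ matrix $B'$ with $|BPv|=|B'Pv|$ for all $v$, whose rows are orthogonal and of nonincreasing length. We have $\|B'\|_F\le1$.

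Let $B_j$ consist of the rows with index in $[2^j,2^{j+1})$, for $0\le j<J$, where $J=\lfloor\log_2d\rfloor+1\le L$. For $j\ge1$, we have $2^{j-1}\|B_j\|_{\rm op}^2\le\|B_{j-1}\|_F^2$. Hence $\sum_j2^j\|B_j\|_{\rm op}^2\le3$.

Fix an $n^{-1}$-net $\mathcal N_j$ of the operator norm unit ball of matrices of the size of $B_j$, with $|\mathcal N_j|\le(3n)^{2^jd}$. These nets do not depend on $B$. Choose $\widetilde B_j\in\mathcal N_j$ within $n^{-1}$ of $B_j$, and stack the blocks into $\widetilde B$. Then
$$
\|\widetilde B-B'\|_{\rm op}\le\sqrt J/n\le n^{-1/4},\qquad\sum_j2^{j/2}\|\widetilde B_j\|_{\rm op}\le\sqrt{3J}+1\le3\sqrt J. \tag{4}
$$

**Step 3. Test functions with small range.** Consider any $j$ and any $b=(\widetilde B_0,\dots,\widetilde B_j)\in\mathcal N_0\times\dots\times\mathcal N_j$. Let $\widetilde B_{\le j}$ be the stacked matrix, and put
$$
h_j=\min_\pi E_\pi|\widetilde B_{\le j}Pz|,\qquad h_{-1}=0 .
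$$
By Lemma 7(i), we can fix a $1$-Lipschitz function $F_b$, depending on $b$ but not on the samples, such that
$$
E_\mu F_b(\widetilde B_{\le j}Pu)-E_\nu F_b(\widetilde B_{\le j}Pw)=h_j .
$$
Define
$$
\varphi_b(v)=F_b(\widetilde B_{\le j-1}Pv,\ \widetilde B_jPv)-F_b(\widetilde B_{\le j-1}Pv,\ 0),
$$
where the first argument is absent when $j=0$. This function has three properties:

- (a) $|\varphi_b(v)|\le\|\widetilde B_j\|_{\rm op}$ whenever $|v|\le1$.
- (b) $|\varphi_b(v)-\varphi_b(v')|\le2|\widetilde B_{\le j}P(v-v')|$.
- (c) $E_\mu\varphi_b(u)-E_\nu\varphi_b(w)\ge h_j-h_{j-1}$.

The first two follow from the Lipschitz property of $F_b$. The third holds because $F_b(\cdot,0)$ is also $1$-Lipschitz.

Let $\tau_j^2=8\cdot2^jd\log(3n)/n$. We further require in the definition of $\mathcal X$ that
$$
|(E_{\hat\mu}-E_\mu)\varphi_b(u)|\le\tau_j\|\widetilde B_j\|_{\rm op}\qquad\text{for all $j$ and $b$}.
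$$
There are at most $(3n)^{2^{j+1}d}$ choices of $b$ at level $j$. By (a) and Hoeffding's inequality, this requirement fails with probability at most
$$
\sum_j2(3n)^{2^{j+1}d}(3n)^{-2^{j+2}d}\le0.04 .
$$
Impose the analogous requirement on $\mathcal Y$.

**Step 4. Summation over blocks.** Return to the blocks chosen in Step 2, and let $\hat h=n^{-1}\sum_i|\widetilde BPz_i|$. By (b) and (c),
$$
h_j-h_{j-1}\le2\hat h+2\tau_j\|\widetilde B_j\|_{\rm op}.
$$
Summing over $j$ and using (4), we obtain
$$
h_{J-1}\le2L\hat h+6\{8dJ\log(3n)/n\}^{1/2}\le2L\hat h+C\varepsilon .
$$
By Step 1 and (4),
$$
\min_\pi E_\pi|Bz|\le h_{J-1}+9n^{-1/4},\qquad \hat h\le n^{-1}\sum_i|Bz_i|+9n^{-1/4}.
$$
This completes the proof. $\square$

**Lemma 2 (Alignment).** *Let $X\in\mathcal X$, $Y\in\mathcal Y$ and $C_2=C_1+2$. There is an overlay $\pi$ such that, for every $f:\Omega\times\Omega'\to[0,1]$, there exists $g\in\mathbb R^n$ with*
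$$
\|g\|_n\le C_2L,\qquad\Big|E_\pi(fz)-\frac1n\sum_ig(i)z_i\Big|\le C_2\varepsilon .
$$

*Proof.* Put $\hat\Sigma=n^{-1}\sum_iz_iz_i^\top$, $S=L^2\hat\Sigma+\varepsilon^2I$ and $\Theta=\{\theta:\theta^\top S\theta\le1\}$. Let $\rho$ be a probability measure on $\Theta$, and let $R=\int\theta\theta^\top d\rho$. Then
$$
\varepsilon^2\operatorname{tr}R\le1,\qquad L^2\operatorname{tr}(\hat\Sigma R)\le1,\qquad\int|\theta^\top z|\,d\rho\le|R^{1/2}z| .
$$
Applying Lemma 1 to $B=\varepsilon R^{1/2}$ gives
$$
\min_\pi\int E_\pi|\theta^\top z|\,d\rho\le2L\{\operatorname{tr}(\hat\Sigma R)\}^{1/2}+C_1\le C_2 .
$$
By Lemma 7(ii), a single overlay $\pi$ satisfies $E_\pi|\theta^\top z|\le C_2$ for all $\theta\in\Theta$.

Given $f$, let $v=E_\pi(fz)$. Then $\theta^\top v\le C_2$ on $\Theta$, which means $v^\top S^{-1}v\le C_2^2$. Set $\theta_0=S^{-1}v$ and $g(i)=L^2\theta_0^\top z_i$. We have
$$
v=\frac1n\sum_ig(i)z_i+\varepsilon^2\theta_0,\qquad L^{-2}\|g\|_n^2+\varepsilon^2|\theta_0|^2=\theta_0^\top S\theta_0\le C_2^2 .
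$$
Both assertions follow. $\square$

**Lemma 3 (Change of Reference Measure).** *With probability at least $0.99$ over $X\sim\mu^{\otimes n}$, for all $l\in[s]$ and all signed measures $\sigma$ on $\Omega$,*
$$
\sum_a\|K_a^l[\sigma]\|^2_{L^2(\lambda_l)}\le\sum_a\|K_a^l[\sigma]\|^2_{L^2(\mu^{\otimes(s-1)})}+40s^{3/2}n^{-1/2}\|\sigma\|_*^2 .
$$

*Proof.* Define
$$
D_l(x,x')=\int\sum_aK_a^l[x]\,K_a^l[x']\ d\big(\lambda_l-\mu^{\otimes(s-1)}\big).
$$
The integrand lies in $[0,1]$. The difference of the two sums in the lemma equals $\sum_{x,x'}\sigma(x)\sigma(x')D_l(x,x')$, which is at most $\|D_l\|_{L^2(\omega\otimes\omega)}\|\sigma\|_*^2$.

Fix $x,x'$. Changing one sample point changes $D_l(x,x')$ by at most $s/n$, so its variance is at most $s^2/(2n)$ by the Efron–Stein inequality. Its mean arises only from repeated sample indices, and is at most $s^2/(2n)$ in absolute value. Since $s^2\le n$, we get $ED_l(x,x')^2\le s^2/n$.

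Next, suppose one or both arguments are sample points. Replace those points inside $\hat\mu$ by independent copies. This changes $D_l$ by at most $2s/n$ and makes the sample independent of the arguments. Hence the second moment is at most $4s^2/n$ in every case.

Expanding $\omega\otimes\omega$ into four product measures gives
$$
\sum_lE\|D_l\|^2_{L^2(\omega\otimes\omega)}\le16s^3/n .
$$
Markov's inequality finishes the proof. $\square$

**Lemma 4 (Closeness of Sampled Tensors).** *Suppose Assumption 1 holds, and Assumption 2 holds with $0.6$ in place of $1/2$. There is a coupling of $X\sim\mu^{\otimes n}$ and $Y\sim\nu^{\otimes n}$ such that, with probability at least $0.38$, for all $a\in A$ and $g_1,\dots,g_s\in\mathbb R^n$,*
$$
\Big|n^{-s}\sum_{e\in[n]^s}\{K_a(X_e)-K'_a(Y_e)\}\,G(e)\Big|\le32s^4n^{-1/3}\prod_l\|g_l\|_n ,
$$
*where $G(i_1,\dots,i_s)=\prod_lg_l(i_l)$.*

*Proof.* We separate small and large values of $G$, in the manner of Friedman et al. (1989).

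**Step 1. A random linear design.** Let $m=\lceil n^{5/3}\rceil$, and draw $e_1,\dots,e_m$ independently and uniformly from $[n]^s$. Let $\Gamma_t$ be the set of pairs $(v,v')$ such that $v=v'$, or $v$ and $v'$ occur together in some $e_{t'}$ with $t'<t$. Call a tuple $(i_1,\dots,i_s)$ *$t$-admissible* if $(i_l,i_{l'})\notin\Gamma_t$ for all $l<l'$. Retaining each $e_t$ that is $t$-admissible gives a linear design $D$.

Draw $X\sim\mu^{\otimes n}$ independently of the tuples. Generate $\xi_t\sim K(X_{e_t})$ for the retained tuples, and give the other tuples a dummy label outside $A$.

By Chernoff's bound, with probability at least $1-n\exp\{-sm/(3n)\}$, every vertex occurs in at most $2sm/n\le4sn^{2/3}$ tuples. On this event, each row of the symmetric relation $\Gamma_t$ has at most $4s^2n^{2/3}$ entries. If all $\|g_l\|_n\le1$, it follows that
$$
n^{-2}\sum_{(v,v')\in\Gamma_t}|g_l(v)g_{l'}(v')|\le4s^2n^{-1/3}.
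$$
Summing over $l<l'$, we obtain
$$
n^{-s}\sum_{e\text{ not $t$-admissible}}|G(e)|\le2s^4n^{-1/3}. \tag{5}
$$

**Step 2. Concentration.** Let $\mathcal N$ be a $1/(2s)$-net of the unit ball of $\|\cdot\|_n$, with $|\mathcal N|\le(1+4s)^n$. Fix $a\in A$ and $g_1,\dots,g_s\in\mathcal N$. Put
$$
\psi(e)=G(e)\,I\{|G(e)|\le n^{1/3}\},\qquad Z_t=I(\xi_t=a)\,\psi(e_t).
$$
Since $n^{-s}\sum_eG(e)^2\le1$, we have
$$
n^{-s}\sum_e|G(e)-\psi(e)|\le n^{-1/3}. \tag{6}
$$
Let $\mathcal F_t$ be generated by $X$ and the first $t$ tuples and labels. Then $|Z_t|\le n^{1/3}$, $E(Z_t^2\mid\mathcal F_{t-1})\le1$, and
$$
E(Z_t\mid\mathcal F_{t-1})=n^{-s}\sum_{e\text{ $t$-admissible}}K_a(X_e)\psi(e).
$$
For $\kappa\ge1$, Lemma 5 and the bound $mn^{-2/3}\ge n$ give
$$
P\Big[\Big|\frac1m\sum_t\{Z_t-E(Z_t\mid\mathcal F_{t-1})\}\Big|\ge\kappa n^{-1/3}\Big]\le2\exp\Big(-\frac{\kappa^2n}{2+4\kappa/3}\Big)\le2e^{-0.3\kappa n}.
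$$
Take $\kappa=20s^2$. The number of choices of $(a,g_1,\dots,g_s)$ is at most $e^n(1+4s)^{sn}\le e^{3s^2n}$. Combining a union bound with (5) and (6), we find that with probability at least $0.99$, for all these choices,
$$
\Big|\frac1m\sum_tI(\xi_t=a)\psi(e_t)-n^{-s}\sum_eK_a(X_e)G(e)\Big|\le8s^4n^{-1/3}. \tag{7}
$$
The same statement holds for $K'$, its sample $Y$ and its labels $\xi'$.

**Step 3. Coupling.** Use the same tuples for both models. Given the tuples, draw $(\xi,\xi')$ from a maximal coupling of $P_K^D$ and $P_{K'}^D$. Then draw $X$ from its conditional law given the tuples and $\xi$, and draw $Y$ from its conditional law given the tuples and $\xi'$. Each model retains the joint law used in Steps 1–2.

With probability at least $0.4-0.02$, we have $\xi=\xi'$ and both versions of (7) hold. Their first terms then coincide. Hence the multilinear form in the lemma is at most $16s^4n^{-1/3}$ in absolute value on $\mathcal N^s$. Lemma 6 completes the proof. $\square$

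## Appendix D. General Technical Lemmas

We use the inequalities of Hoeffding, Chernoff, Pinsker and Efron–Stein in their standard forms (Boucheron et al., 2013), together with the following facts.

**Lemma 5 (Freedman, 1975).** *Let $M_1,\dots,M_m$ be martingale differences with $|M_t|\le R$, whose conditional variances sum to at most $V$ almost surely. Then, for $x>0$,*
$$
P\Big(\Big|\sum_tM_t\Big|\ge x\Big)\le2\exp\Big\{-\frac{x^2}{2(V+Rx/3)}\Big\}.
$$

**Lemma 6 (Nets).** *The unit ball of an $N$-dimensional normed space contains a $\delta$-net with at most $(1+2/\delta)^N$ points. If $\delta=1/(2s)$, the norm of an $s$-linear form is at most twice its maximum absolute value on $s$-tuples of net points.*

*Proof.* The first claim is the usual volume bound for a maximal $\delta$-separated set. For the second, replace the arguments by net points one at a time. The total error is at most $s\delta=1/2$ times the norm of the form. $\square$

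**Lemma 7 (Duality and Minimax).**

*(i) (Villani, 2009.) For finitely supported laws of random vectors $V,V'$ in a Euclidean space, the minimum of $E|V-V'|$ over couplings equals the maximum of $EF(V)-EF(V')$ over $1$-Lipschitz functions $F$.*

*(ii) (Sion, 1958.) Let $\Pi$ be a polytope and $\Theta$ a compact metric space. If $\Phi:\Pi\times\Theta\to\mathbb R$ is continuous and affine in its first argument, then*
$$
\min_{\pi\in\Pi}\max_{\theta\in\Theta}\Phi(\pi,\theta)=\max_\rho\min_{\pi\in\Pi}\int\Phi(\pi,\theta)\,d\rho(\theta),
$$
*where $\rho$ ranges over the probability measures on $\Theta$.*
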